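\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ham}{Ham}

\title{Groups of area-preserving homeomorphisms with no action on the line or the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an infinite, finitely generated group of area-preserving homeomorphisms of the plane, supported in a disc, all of whose actions on the line and on the circle are trivial. In particular, the group of area-preserving homeomorphisms of the disc that fix the boundary is not left orderable. The elements of our group are bi-Lipschitz and differentiable at every point. No such group can be $C^1$.

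The same argument applies to smooth maps of closed manifolds of dimension at least two. Every finite set of diffeomorphisms isotopic to the identity lies in a finitely generated group of such diffeomorphisms with no nontrivial action on the line or the circle, and the same holds for Hamiltonian diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Thurston's stability theorem, combined with a theorem of Burns and Hale, shows that a group of $C^1$ diffeomorphisms of the plane supported in a disc is \emph{left orderable}: it has a total order invariant under left multiplication. For a countable group, this means that it also acts faithfully on the line, preserving orientation. The argument needs a global fixed point and a continuous derivative at that point. We ask whether an invariant area can take the place of the derivative, and whether the fixed point is needed at all.

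There are several positive results. Calegari \cite{Ca} showed that a group of orientation-preserving $C^1$ diffeomorphisms of the plane with a bounded orbit is \emph{circularly orderable}, which for a countable group means that it has a faithful orientation-preserving action on the circle. Mann \cite{Ma} proved two theorems about orientation-preserving groups whose orbits in the plane are uniformly bounded. If such a group preserves area, it has a global fixed point. If it is $C^1$, it is left orderable. Calegari and Rolfsen \cite{CR} ordered groups of piecewise linear and of $C^1$ homeomorphisms of manifolds that fix a nonempty boundary pointwise.

Whether the group of all homeomorphisms of the disc fixing the boundary is left orderable was a well-known problem; see \cite[Question 9]{Na}. Hyde \cite{Hy} showed that it is not, and Triestino \cite{Tr} recast the proof dynamically and extended it to actions on the circle. Hyde's group contains translations of the plane, transported to the open disc, so it preserves no nonzero finite measure there. This left open the possibility that recurrence, which produces the fixed point in Mann's first theorem, also produces the order in her second. Our main result is that it does not.

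\begin{theorem}\label{thm}
Let $D$ be the open unit ball in $\R^d$, $d\geq 2$. There is an infinite, finitely generated group $\Gamma$ of volume-preserving homeomorphisms of $\R^d$, equal to the identity outside $D$, such that every action of $\Gamma$ by homeomorphisms on the line or on the circle is trivial. The elements of $\Gamma$ are bi-Lipschitz, differentiable at every point of $\R^d$, and $C^\infty$ on $D$.
\end{theorem}

Hence the group of area-preserving homeomorphisms of the disc fixing the boundary is neither left orderable nor circularly orderable. For $d=2$, the group $\Gamma$ satisfies every hypothesis of both theorems of \cite{Ma} except continuity of the derivative along one circle. The regularity is therefore sharp, as we explain in Section \ref{sharpness}.

The proof is a maximum principle. Roughly, in any action on the circle, an element supported in a small ball is dominated by an element supported in a nearby ball, and so a finite system of such elements can have no largest member. Smoothness is lost only because the balls must shrink near $\partial D$. On a closed manifold there is no such loss, and we obtain the following.

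\begin{theorem}\label{closed}
Let $M$ be a closed, connected manifold of dimension at least two, and let $G$ be one of the following groups of $C^\infty$ diffeomorphisms:
\begin{enumerate}[(i)]
\item the identity component $\Diff_0(M)$ of the diffeomorphism group;
\item the Hamiltonian group $\Ham(M,\omega)$ of a symplectic form;
\item if $\dim M\geq3$, the kernel of the flux homomorphism on the identity component of the group preserving a volume form.
\end{enumerate}
Then every finite subset of $G$ lies in a finitely generated subgroup of $G$ all of whose actions by homeomorphisms on the line and on the circle are trivial. In particular, $G$ is neither left orderable nor circularly orderable.
\end{theorem}

This includes torsion-free groups such as $\Diff_0$ and $\Ham$ of a surface of genus at least two, whose orderability, as far as we know, had not been decided. Chen and Mann \cite{CM} proved that the whole group $\Diff_0(M)$ has no nontrivial action on a one-manifold. Their theorem holds equally for the compactly supported diffeomorphisms of the plane, every countable subgroup of which acts faithfully on the line. So it says nothing about orders or about finitely generated subgroups, and Theorem \ref{closed} shows that here closed and open manifolds differ.

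We conclude with an application, which shows that for groups generated by all the diffeomorphisms of some open sets, the fixed point in Thurston's argument is exactly what is needed.

\begin{corollary}\label{fixed}
Let $M$ be as above and let $\mathcal U$ be a family of open subsets of $M$. Let $G$ be generated by the time-one maps of all smooth isotopies, or of all Hamiltonian functions, compactly supported in members of $\mathcal U$. Then $G$ is left orderable if and only if it is circularly orderable, if and only if it has a global fixed point in $M$.
\end{corollary}

\section{Proof of Theorem \ref{thm}}\label{proof}

The idea of controlling an element through another that conjugates it to its inverse is taken from \cite{Hy} and \cite{Tr}. We also use Banyaga's fragmentation argument \cite{Ba1}, and commutator identities for disjointly supported maps of the kind familiar from proofs of simplicity such as \cite{Ep}.

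Write $[a,b]=aba^{-1}b^{-1}$, and let $H'$ and $H''$ be the first and second derived subgroups of a group $H$. An element of $H$ is \emph{reversible in $H$} if it is conjugate in $H$ to its inverse. If $G$ is a group of homeomorphisms of a space $X$ and $U\subset X$, let $G_U$ be the subgroup of elements that are the identity outside $U$. Say that $g$ \emph{swaps} $U$ if $g(U)\cap U=\emptyset$ and $g^2$ is the identity on $U$. The maximum principle is the following statement.

\begin{lemma}\label{max}
Let $\Gamma$ be a group of homeomorphisms of $X$. Let $U_1,\dots,U_m\subset X$, let $g_1,\dots,g_m\in\Gamma$, and let $S$ be a finite subset of $\Gamma$. Suppose that
\begin{enumerate}
\item each $g_i$ swaps $U_i$, and has the form $ab^{-1}$, where $a,b\in\Gamma$ commute and are conjugate in $\Gamma$;
\item each element of $S$ is reversible in $(\Gamma_{U_j})'$ for some $j$;
\item each $g_i^2$ is a product of elements of $S$ that are the identity on $U_i$.
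\end{enumerate}
Then in any orientation-preserving action of $\Gamma$ on the circle, every element of $S$ acts trivially.
\end{lemma}

\begin{proof}
Fix such an action, and let $Z_j$ be the set of points of the circle fixed by $g_j$. Rotation number is invariant under conjugation and additive on commuting elements, so $g_j$ has rotation number zero by (1). Thus $Z_j$ is nonempty, and it is also the fixed set of $g_j^2$.

We claim that $(\Gamma_{U_j})'$ fixes $Z_j$ pointwise. The group $\Gamma_{U_j}$ commutes with $g_j^2$, so it preserves $Z_j$. Let $h,k\in\Gamma_{U_j}$. Since $g_j$ is the identity on $Z_j$, the elements $k$ and $g_jkg_j^{-1}$ agree on $Z_j$. The second is supported in $g_j(U_j)$, so it commutes with $h$. Hence $[h,k]$ is the identity on $Z_j$, as claimed.

In particular, each $f\in S$ has a fixed point on the circle. Call the components of the complement of its fixed set the \emph{arcs} of $f$. Each is $f$-invariant, and $f$ moves all of its points in the same direction. Suppose that some element of $S$ acts nontrivially. A point lies in at most $|S|$ arcs of elements of $S$, so among all these arcs there is one, $I$, that is maximal under inclusion. Say $I$ is an arc of $f\in S$, and choose $j$ and $k\in(\Gamma_{U_j})'$ with $f\in(\Gamma_{U_j})'$ and $kfk^{-1}=f^{-1}$.

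Let $e\in S$ be the identity on $U_j$. Then $e$ commutes with $f$ and permutes the arcs of $f$. If $e(I)\neq I$, then $e$ moves every point of $I$. In that case $I$ lies in an arc of $e$, which also contains $e(I)$, contradicting maximality. So $e(I)=I$.

By (3), $g_j^2$ therefore preserves $I$, and the endpoints of $I$ belong to $Z_j$. By the claim $k$ fixes these endpoints, so $k(I)=I$. But then $kfk^{-1}=f^{-1}$ moves the points of $I$ in the same direction as $f$ does, which is absurd.
\end{proof}

We next build the required elements in a single chart. Fix $n$ with $2\leq 2n\leq d$, and write points of $\R^d$ as $(p,q,y)\in\R^n\times\R^n\times\R^{d-2n}$. In the case of the plane, $n=1$ and there is no $y$. A smooth, compactly supported, time-dependent function $F_t$ generates a flow by Hamilton's equations in $(p,q)$, with $y$ held fixed. We call these flows \emph{Hamiltonian}. They preserve volume, and they are Hamiltonian in the usual sense when $d=2n$. Recall that if $F_t$ and $K_t$ generate $\phi_t$ and $\psi_t$, then
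\begin{equation}\label{comp}
(K_t-F_t)\circ\phi_t \quad\text{generates}\quad \phi_t^{-1}\psi_t .
\end{equation}
For an open set $\Omega$, let $\cH(\Omega)$ be the group of time-one maps of functions compactly supported in $\Omega$. Conjugation by a translation or homothety $s$ takes $\cH(\Omega)$ to $\cH(s\Omega)$. We write $T_uh$ for the conjugate $x\mapsto h(x-u)+u$ of $h$. We write $B(x,r)$ for the open ball of center $x$ and radius $r$, and $B(r)$ for $B(0,r)$.

Let $\Pi$ be the $(p_1,q_1)$-plane. Translations parallel to $\Pi$ are generated by linear functions. Suppose that finitely many closed balls move by such translations and remain disjoint. By cutting off the linear functions, we can extend the motion to a Hamiltonian flow supported in any given neighborhood of the region swept out.

If $z\in\cH(B(x,r))$ and $u\in\Pi$ has length $3r$, we call $z\,(T_uz)^{-1}$ a \emph{double} of $z$. It agrees with $z$ on $B(x,r)$. It is a commutator in $\cH(B(x,5r))$, because that group contains an element translating $B(x,r)$ by $u$. For $h,k\in\cH(B(x,r))$, disjointness of supports gives $[h,k]=[h\,(T_uh)^{-1},\,k\,(T_{-u}k)^{-1}]$. Therefore
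\begin{equation}\label{derived}
\cH(B(x,r))'\subset \cH(B(x,5r))''.
\end{equation}
Doubles are useful because they break into arbitrarily small reversible pieces.

\begin{lemma}\label{frag}
Let $r\geq2$, let $z\in\cH(B(r))$, and let $0<\epsilon<1$. Any double of $z$ is a product of elements each of which is reversible in $\cH(B)''$ for some ball $B\subset B(5r)$ of radius $\epsilon$. If $z\in\cH(B(r)\setminus\overline{B(2)})$, then the balls can be taken disjoint from $B(1)$.
\end{lemma}

\begin{proof}
Let $\Omega=B(4r)$ for the first statement, and $\Omega=B(4r)\setminus\overline{B(2)}$ for the second. Let $L$ be the set of products of elements that are reversible in $\cH(B(x,\epsilon))''$ for some $x\in\Omega$. This is a group, and it is enough to show that it contains the double. Put $\delta=\epsilon/200$.

First let $h\in\cH(B(x,\delta))$, and let $w\in\Pi$ satisfy $3\delta\leq\|w\|\leq5\delta$. Move the closed $\delta$-balls about $x$ and $x+w$ by translations, so that their centers make a half-turn about their midpoint. This gives $k\in\cH(B(x,7\delta))$ that is translation by $w$ on the first ball and by $-w$ on the second. The element $f=h\,(T_wh)^{-1}$ equals $[h,k]$, and $kfk^{-1}=f^{-1}$. A double of $k$ also conjugates $f$ to $f^{-1}$, and lies in $\cH(B(x,35\delta))'$. By \eqref{derived}, $f$ is reversible in $\cH(B(x,175\delta))''$.

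If instead $\|w\|\leq\delta$, choose $v\in\Pi$ of length $4\delta$ and write
$$h\,(T_wh)^{-1}=\bigl(h\,(T_vh)^{-1}\bigr)\bigl(T_wh\,(T_vh)^{-1}\bigr)^{-1}.$$
By the previous paragraph, both factors are reversible in $\cH(B(x,\epsilon))''$. Now $\Omega$ meets each plane parallel to $\Pi$ in a connected set. Taking steps of length at most $\delta$ along a path in that set, we conclude that
\begin{equation}\label{steps}
h\,(T_wh)^{-1}\in L \quad\text{whenever } h\in\cH(B(x,\delta)),\ w\in\Pi,\ \text{and } x,\,x+w\in\Omega.
\end{equation}

Next we write $z=h_1\cdots h_N$, with $h_l\in\cH(B(x_l,\delta))$ and $x_l\in B(r)\cap\Omega$. Let $F_t$ generate $z$ and be supported in $B(r)\cap\Omega$. Take a finite partition of unity $\lambda_1,\lambda_2,\dots$ on its support, subordinate to balls of radius $\delta/2$ centered in that support. On a short time interval, let $\phi^l_t$ be the flow of $(\lambda_1+\dots+\lambda_l)F_t$ starting from the identity. By \eqref{comp}, $(\phi_t^{l-1})^{-1}\phi^l_t$ is generated by $(\lambda_lF_t)\circ\phi^{l-1}_t$. If the interval is short enough, this function is supported in the corresponding ball of radius $\delta$. Dividing $[0,1]$ into short intervals gives the factorization.

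Finally, let the double be $z\,(T_uz)^{-1}$, and put $\zeta=(T_{-u}h_1)^{-1}\cdots(T_{-u}h_N)^{-1}$. The three families $h_l$, $T_uh_l$ and $T_{-u}h_l$ are supported in three disjoint balls, so
$$z\zeta=\prod_{l=1}^N h_l\,(T_{-u}h_l)^{-1},\qquad (T_uz)\zeta=\prod_{l=1}^N T_uh_l\,(T_{-u}h_l)^{-1}.$$
The points $x_l$ and $x_l\pm u$ lie in $\Omega$, so both products belong to $L$ by \eqref{steps}. Hence so does $(z\zeta)((T_uz)\zeta)^{-1}=z\,(T_uz)^{-1}$.
\end{proof}

To obtain hypothesis (3) of Lemma \ref{max}, we need a swap whose square can be undone without touching the swapped ball. In the plane, a rotation by $\pi$ that is cut off radially will not do, since its square is a Dehn twist around that ball. Translations avoid this problem.

\begin{lemma}\label{swap}
There is $a_0\in\cH(\R^d)$ that swaps $B(1)$ and has $a_0^2\in\cH(\R^d\setminus\overline{B(2)})$.
\end{lemma}

\begin{proof}
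Take $v\in\Pi$ of length $7$. As above, move the closed balls of radius $3$ about $0$ and $v$ by translations through a half-turn about their midpoint. Let $\phi$ be the resulting element of $\cH(\R^d)$. It swaps $B(1)$. Running the flow twice gives a Hamiltonian flow $\psi_t$, $0\le t\le 1$, from the identity to $\phi^2$. On $B(3)$ it is translation by a vector $(u_1(t),u_2(t))\in\Pi$ of length at most $7$, which vanishes at $t=0$ and $t=1$.

Let $\xi_s$ and $\eta_s$ be autonomous Hamiltonian flows whose vector fields agree on $B(20)$ with the two coordinate vector fields of $\Pi$. Then $\theta_t=\xi_{u_1(t)}\eta_{u_2(t)}$ is a Hamiltonian flow that agrees with $\psi_t$ on $B(3)$, and $\theta_1$ is the identity. So $\theta_t^{-1}\psi_t$ is a Hamiltonian flow from the identity to $\phi^2$ that fixes $B(3)$ pointwise. If $F_t$ generates it, then $F_t(p,q,y)=F_t(0,0,y)$ on $B(3)$.

It remains to remove this value. Choose a ball $B(r)$ containing $B(3)$ and the supports of $\phi$ and of all the $F_t$. Choose a compactly supported smooth function $\beta$ equal to $1$ on $B(r)$, and let $\kappa_t$ be the flow of
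$$K_t=-\tfrac12F_t(0,0,y)\,\beta .$$
On $B(r)$ this function depends only on $t$ and $y$, so $\kappa_t$ is the identity there. On each slice $y=\text{constant}$, $\kappa_t$ is a reparametrization of the flow of $\beta$, so $\kappa_t^2$ is generated by $2K_t$. The vector fields of $F_t$ and $K_t$ have disjoint supports. Hence $F_t+2K_t$ has time-one map $\phi^2\kappa_1^2=(\phi\kappa_1)^2$. This function vanishes on $B(3)$, so we may take $a_0=\phi\kappa_1$.
\end{proof}

We now fix five elements of $\cH(\R^d)$. Each is a double with respect to some ball $B(r)$. Since a double agrees with the original map on $B(r)$, the stated properties survive doubling when $r$ is large.
\begin{itemize}
\item Let $a$ be a double of $a_0$. It swaps $B(1)$, and $a^2\in\cH(B(r_1)\setminus\overline{B(2)})$ and $a\in\cH(B(r_1))$ for some $r_1$.
\item Let $g=a\,(T_ua)^{-1}$ be a double of $a$ with respect to $B(r_1)$. Then $g$ swaps $B(1)$, and $g^2$ is a double of $a^2$.
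\item Let $c$ be a double that translates $B(r_1)$ by $u$, so that $cac^{-1}=T_ua$.
\item Take $v\in\Pi$ of length $3$. Let $\tau$ be a double that is translation by $v$ on both $B(1)$ and $B(v,1)$.
\item Let $\sigma$ be a double that is the identity on $B(1)$ and translation by $v$ on $B(v,1)$.
\end{itemize}
Let $R$ be five times the largest radius used in forming these doubles. For every $\epsilon\in(0,1)$, Lemma \ref{frag} factors each of $a$, $c$, $\tau$, $\sigma$ and $g^2$ using $\epsilon$-balls in $B(R)$. For $g^2$, the balls are disjoint from $B(1)$.

To assemble copies of this model, let $G$ be a group of homeomorphisms of a $d$-manifold $X$. A \emph{uniform atlas} for $G$ is a family of embeddings $s_\alpha\colon B(R)\to X$, whose index set is divided into finitely many nonempty classes $A_1,\dots,A_m$, with the following properties.
\begin{enumerate}[(a)]
\item Embeddings in the same class have disjoint images.
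\item Let $A$ be a subset of one class and let $h\in\cH(B(R))$. Then $G$ contains the map $\Phi_A(h)$ that equals $s_\alpha hs_\alpha^{-1}$ on the image of $s_\alpha$ for each $\alpha\in A$, and is the identity elsewhere.
\item There is $\epsilon\in(0,1)$ such that for each $\alpha$ and each ball $B\subset B(R)$ of radius $\epsilon$, we have $s_\alpha(B)\subset s_\beta(B(1))$ for some $\beta$.
\end{enumerate}
Each $\Phi_A$ is a homomorphism. Put $U_i=\bigcup_{\alpha\in A_i}s_\alpha(B(1))$, and let $P$ be the subgroup of $G$ generated by $(G_{U_1})',\dots,(G_{U_m})'$.

\begin{proposition}\label{atlas}
If $G$ has a uniform atlas, then every finite subset of $P$ lies in an infinite, finitely generated subgroup $\Gamma$ of $G$ all of whose actions by homeomorphisms on the line and on the circle are trivial.
\end{proposition}

\begin{proof}
Let $a_i,c_i,g_i,\tau_i,\sigma_i$ be the images of the five model elements under $\Phi_{A_i}$. By (a), $g_i$ swaps $U_i$ and $\tau_i(U_i)$ is disjoint from $U_i$. Also $\sigma_i$ is the identity on $U_i$ and agrees with $\tau_i$ on $\tau_i(U_i)$.

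Factor $a$, $c$, $\tau$, $\sigma$ and $g^2$ as above, with the $\epsilon$ of (c). Let $f$ be one of the factors and $B$ its ball. For each $i$, use (c) to partition $A_i$ into sets $A_{i1},\dots,A_{im}$, depending on $f$, with $s_\alpha(B)\subset U_j$ for $\alpha\in A_{ij}$. Then
$$\Phi_{A_i}(f)=\Phi_{A_{i1}}(f)\cdots\Phi_{A_{im}}(f).$$
Since $\Phi_{A_{ij}}$ maps $\cH(B)$ into $G_{U_j}$, the element $\Phi_{A_{ij}}(f)$ is reversible in $(G_{U_j})''$. Let $S$ be the finite set of all these elements. Then $a_i$, $c_i$, $\tau_i$ and $\sigma_i$ are products of elements of $S$, and $g_i^2$ is a product of elements of $S$ that are the identity on $U_i$.

Write each element of $S$, and an element that reverses it, as products of commutators of elements of the appropriate group $(G_{U_j})'$. Let $E_j\subset(G_{U_j})'$ be the finite set of elements used. Enlarge the sets $E_j$ so that the given finite subset of $P$ lies in the group they generate.

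For $h,k\in G_{U_j}$ we have
\begin{gather}
[h,k]=[h,\tau_j]\,[k,\tau_j]\,[kh,\tau_j]^{-1},\label{gen}\\
\sigma_j[h,\tau_j]\sigma_j^{-1}=[h,\tau_j^2]=[h,\tau_j]\cdot\tau_j[h,\tau_j]\tau_j^{-1}.\label{kill}
\end{gather}
Indeed, $[h,\tau_j]$ equals $h$ on $U_j$, equals $\tau_jh^{-1}\tau_j^{-1}$ on $\tau_j(U_j)$, and is the identity elsewhere. This gives \eqref{gen} and the first equality in \eqref{kill}. The second equality holds in any group. By \eqref{gen}, there is a group $\Gamma$ that contains every $E_j$ and is generated by finitely many elements $[h,\tau_j]$, with $1\le j\le m$ and $h\in G_{U_j}$.

Since $E_j\subset\Gamma_{U_j}$, each element of $S$ is reversible in some $(\Gamma_{U_j})'$. In particular $\Gamma$ contains $S$, and hence contains $a_i$, $c_i$, $\tau_i$, $\sigma_i$ and $g_i=a_i(c_ia_ic_i^{-1})^{-1}$. The elements $a_i$ and $c_ia_ic_i^{-1}$ commute, so all the hypotheses of Lemma \ref{max} hold. Thus in any orientation-preserving action of $\Gamma$ on the circle, $S$ acts trivially, and so do all the $\sigma_j$ and $\tau_j$. By \eqref{kill}, each generator of $\Gamma$ then acts in the same way as its square. So the action is trivial.

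A nontrivial finitely generated abelian group acts nontrivially on the circle by rotations, so $\Gamma$ is perfect. Every action of $\Gamma$ on the circle therefore preserves orientation, and is trivial. An action on the line extends to the circle by adding a fixed point, so it is trivial too. Finally, a nontrivial compactly supported diffeomorphism of $\R^d$ has infinite order, since otherwise it would be an isometry of some Riemannian metric fixing an open set. So $g_1$ has infinite order, and $\Gamma$ is infinite.
\end{proof}

We can now finish the proof of the theorem. Let $G$ consist of the homeomorphisms of $\R^d$ that are the identity outside $D$, restrict to volume-preserving $C^\infty$ diffeomorphisms of $D$, and together with their inverses are everywhere differentiable with bounded derivative. This is a group, and its elements are bi-Lipschitz by the mean value inequality. By Proposition \ref{atlas}, we only need a uniform atlas for $G$. We obtain it from a covering of Whitney type.

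For $x\in D$, put
$$r(x)=\frac{(1-\|x\|)^2}{10R},\qquad W_x=B(x,Rr(x)).$$
On $W_x$, the distance to $\partial D$ stays between $0.9$ and $1.1$ times its value at $x$. So $W_x\subset D$, and $r(x)\leq 2r(x')$ whenever $W_x$ meets $W_{x'}$. Choose a maximal family of points $x_\alpha\in D$ for which the balls $B(x_\alpha,r_\alpha/6)$ are disjoint, where $r_\alpha=r(x_\alpha)$. Let $s_\alpha(x)=x_\alpha+r_\alpha x$, so that the image of $s_\alpha$ is $W_\alpha=W_{x_\alpha}$.

For any $x\in D$, maximality implies that $B(x,r(x)/6)$ meets some $B(x_\beta,r_\beta/6)$, and so $x\in B(x_\beta,r_\beta/2)$. If also $x\in W_\alpha$, then $r_\alpha\leq2r_\beta$, and hence $B(x,r_\alpha/4)\subset B(x_\beta,r_\beta)$. This is (c), with $\epsilon=1/4$.

If $W_\beta$ meets $W_\alpha$, then $B(x_\beta,r_\beta/6)$ has radius at least $r_\alpha/12$ and lies in $B(x_\alpha,4Rr_\alpha)$. Comparing volumes, there are at most $(48R)^d$ such $\beta$ for each $\alpha$. The index set is countable, so we can assign its elements one at a time to finitely many classes in such a way that (a) holds.

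To check (b), note that the $W_\alpha$ meeting a compact subset of $D$ have radii bounded below, so there are finitely many of them. Thus $\Phi_A(h)$ is a volume-preserving $C^\infty$ diffeomorphism of $D$. Each $s_\alpha$ is a homothety followed by a translation, so the derivative of $\Phi_A(h)$ on $D$ is bounded by $\sup\|Dh\|$. A point $x\in W_\alpha$ is moved by at most the diameter of $W_\alpha$, which is less than $(1-\|x\|)^2$. Hence $\Phi_A(h)$ is differentiable at each point of $\partial D$, with derivative the identity. The same applies to its inverse $\Phi_A(h^{-1})$, so $\Phi_A(h)\in G$. This proves Theorem \ref{thm}. \qed

\section{Sharpness of the construction}\label{sharpness}

Here we show that the group in Theorem \ref{thm} cannot be made $C^1$, and that finiteness is essential to the maximum principle. Both points rest on two classical results.

\begin{theorem}[Thurston stability \cite{Th1}]
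A nontrivial, finitely generated group of germs of $C^1$ diffeomorphisms of $\R^d$, all fixing $0$ with derivative the identity, surjects onto $\Z$.
\end{theorem}

\begin{theorem}[Burns--Hale \cite{BH}]
If every nontrivial finitely generated subgroup of a group surjects onto $\Z$, then the group is left orderable.
\end{theorem}

Their standard consequence, used in similar forms in \cite{Ca,CR,Ma}, is the following.

\begin{fact}\label{fact}
Let $G$ be a group of $C^1$ diffeomorphisms of a connected manifold. If each finitely generated subgroup of $G$ fixes some nonempty open set pointwise, then $G$ is left orderable.
\end{fact}

Indeed, let $H$ be a nontrivial finitely generated subgroup, and take a point on the frontier of the interior of its fixed set. There $H$ has trivial derivative and a nontrivial group of germs, so $H$ surjects onto $\Z$.

Thus no group as in Theorem \ref{thm} consists of $C^1$ diffeomorphisms. By \cite{CR}, it cannot consist of piecewise linear homeomorphisms either. Our group also shows that an invariant area does not compensate for a discontinuous derivative in Thurston's theorem. The sets $U_i$ cover $D$, so every point of $D$ is moved by some $g_i$. Hence the germs of $\Gamma$ at any point of $\partial D$ form a nontrivial, finitely generated, perfect group of area-preserving maps, all with derivative the identity.

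One can have smooth maps of the plane at the price of unbounded orbits. The next example shows that the common bound on orbits in Mann's orderability theorem cannot be replaced by a separate bound for each element, even when area is preserved.

\begin{example}\label{ex1}
Let $G$ be the group of area-preserving $C^\infty$ diffeomorphisms $h$ of $\R^2$ with $\sup_x\|h(x)-x\|<\infty$. Put $s_\alpha(x)=x+\alpha$ for $\alpha\in\frac12\Z^2$, and take as classes the cosets of $N\Z^2$ for an integer $N>2R$. This is a uniform atlas with $\epsilon=1/4$. So $G$ has an infinite, finitely generated subgroup with no nontrivial action on the line or the circle.
\end{example}

\begin{example}\label{ex2}
Use the same embeddings, but put each in a class of its own. The proof of Proposition \ref{atlas} now gives a countable subgroup of $\cH(\R^2)$ satisfying hypotheses (1)--(3) of Lemma \ref{max}, with infinitely many sets $U_i$ and an infinite set $S$. By Fact \ref{fact}, this group acts faithfully on the line. So the lemma fails without finiteness: every arc is then contained in a larger one.
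\end{example}

\section{Diffeomorphisms of closed manifolds and global fixed points}\label{section closed}

On a closed manifold finitely many charts suffice, so Proposition \ref{atlas} applies to groups of smooth maps. To place an arbitrary finite set inside the resulting subgroup we use one further result.

\begin{theorem}[Thurston \cite{Th2}, Banyaga \cite{Ba1}; see \cite{Ba2} for all three cases]\label{simple}
The groups in (i), (ii) and (iii) of Theorem \ref{closed} are simple.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{closed}]
Let $d=\dim M$. In the model of Section \ref{proof}, take $n=d/2$ in case (ii) and $n=1$ otherwise. Around each point of $M$ choose coordinates, which are Darboux in case (ii) and volume-preserving in case (iii). Precomposing with a homothety, we get a smooth embedding $s$ of $\overline{B(R)}$ that sends $0$ to the given point. For $h\in\cH(B(R))$, the map $shs^{-1}$, extended by the identity, lies in $G$. In case (iii) its flux vanishes because it is the time-one map of a volume-preserving isotopy supported in a ball.

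Choose finitely many such embeddings $s_1,\dots,s_m$ so that the sets $U_i=s_i(B(1))$ cover $M$, and put each in its own class. Properties (a) and (b) are immediate, and (c) follows from the Lebesgue number lemma. By Proposition \ref{atlas}, it remains to show that $P=G$.

Fix a metric on $M$. Let $P_\delta$ be generated by the groups $(G_V)'$, where $V$ ranges over open sets of diameter less than $\delta$, and let $N=\bigcap_{\delta>0}P_\delta$. Given $h\in G$ and $\delta>0$, uniform continuity provides $\delta'>0$ with $hP_{\delta'}h^{-1}\subset P_\delta$. So $N$ is normal in $G$. By Lemma \ref{frag} it contains the nontrivial element $s_1as_1^{-1}$, and Theorem \ref{simple} gives $N=G$. If $\delta$ is a Lebesgue number of the cover, then $P_\delta\subset P$, so $P=G$.

Finally, a left or circular order on $G$ would restrict to each countable subgroup and give it a faithful action on the line or the circle. So $G$ has neither.
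\end{proof}

\begin{proof}[Proof of Corollary \ref{fixed}]
The global fixed points of $G$ are exactly the points that lie in no member of $\mathcal U$. Suppose that $x$ is one. A finitely generated subgroup of $G$ is supported in a compact subset of $\bigcup\mathcal U$, so it fixes a neighborhood of $x$ pointwise. By Fact \ref{fact}, $G$ is left orderable, and hence circularly orderable.

If there is no global fixed point, then $\mathcal U$ covers $M$. We can then choose the embeddings in the previous proof so that each has image in a member of $\mathcal U$. They form a uniform atlas for $G$, and Proposition \ref{atlas} shows that $G$ is neither left nor circularly orderable.
\end{proof}

Both hypotheses on $M$ in Theorem \ref{closed} are needed. In dimension one the conclusion plainly fails. If $M$ is connected and noncompact, then its compactly supported diffeomorphisms form a left orderable group by Fact \ref{fact}.

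\begin{thebibliography}{Th2}

\bibitem[Ba1]{Ba1} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978), 174--227.

\bibitem[Ba2]{Ba2} A. Banyaga, \emph{The structure of classical diffeomorphism groups}, Mathematics and its Applications 400, Kluwer, 1997.

\bibitem[BH]{BH} R. G. Burns and V. W. D. Hale, \emph{A note on group rings of certain torsion-free groups}, Canad. Math. Bull. 15 (1972), 441--445.

\bibitem[Ca]{Ca} D. Calegari, \emph{Circular groups, planar groups, and the Euler class}, Geom. Topol. Monogr. 7 (2004), 431--491.

\bibitem[CR]{CR} D. Calegari and D. Rolfsen, \emph{Groups of PL homeomorphisms of cubes}, Ann. Fac. Sci. Toulouse Math. 24 (2015), 1261--1292.

\bibitem[CM]{CM} L. Chen and K. Mann, \emph{There are no exotic actions of diffeomorphism groups on 1-manifolds}, Groups Geom. Dyn. 17 (2023).

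\bibitem[Ep]{Ep} D. B. A. Epstein, \emph{The simplicity of certain groups of homeomorphisms}, Compositio Math. 22 (1970), 165--173.

\bibitem[Hy]{Hy} J. Hyde, \emph{The group of boundary fixing homeomorphisms of the disc is not left-orderable}, Ann. of Math. 190 (2019), 657--661.

\bibitem[Ma]{Ma} K. Mann, \emph{Bounded orbits and global fixed points for groups acting on the plane}, arXiv:1103.5060.

\bibitem[Na]{Na} A. Navas, \emph{Group actions on 1-manifolds: a list of very concrete open questions}, Proceedings of the ICM 2018; arXiv:1712.06462.

\bibitem[Th1]{Th1} W. P. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974), 347--352.

\bibitem[Th2]{Th2} W. P. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\bibitem[Tr]{Tr} M. Triestino, \emph{On James Hyde's example of non-orderable subgroup of $\mathrm{Homeo}(D,\partial D)$}, arXiv:1912.05386.

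\end{thebibliography}

\end{document}
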